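# Decomposition of convex programs with n coupling constraints in Θ̃(√n) rounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** In dual decomposition a coordinator announces prices for $n$ coupling constraints, and each agent answers by solving its own Lagrangian subproblem. We study how many rounds are needed when polynomially many prices may be announced in parallel. At high accuracy the standard estimate is $O(n\ln(1/\epsilon))$, which cutting-plane methods attain with one price per round. We give a method that needs $O(\sqrt n\ln(n/\epsilon))$ rounds, without smoothness, strong convexity or barrier functions. The size of the program affects only the number of prices per round, and does so polynomially. The same estimate holds for every family of Lipschitz convex functions with polynomial metric entropy. For agents with polynomially many extreme plans, the method is a polynomial-time variant of Dantzig–Wolfe decomposition. We also show that $\Omega(\sqrt{n/\ln n})$ rounds are necessary for linear programs of polynomial size, so the exponent $1/2$ is optimal.

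## I. Introduction

Many problems in networks, distributed control and planning have a separable objective and a set of coupling constraints. Price decomposition [3] solves them without access to the local models. Since the subproblems can be solved simultaneously, the sequential cost is the number of rounds between the coordinator and the agents.

Necoara and Suykens [1] used Nesterov's smoothing [2] to reduce this number from $O(1/\epsilon^2)$ to $O(1/\epsilon)$. Their later interior-point method [4] depends only logarithmically on $1/\epsilon$. However, it needs barriers and Hessians from the agents, and its iteration count grows with the total size of the local problems. Recent first-order estimates for separable programs [5] and for packing and covering programs [6] are polynomial in $1/\epsilon$. Cutting-plane methods [7], [8] need $\tilde O(n\ln(1/\epsilon))$ rounds, where $n$ is the number of coupling constraints.

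Whether parallel queries can reduce this last estimate is a question going back to Nemirovski [9]. Randomized smoothing gives $O(n^{1/4}/\epsilon)$ rounds [10]. Bubeck, Jiang, Lee, Li and Sidford [11] improved this to $\tilde O(n^{1/3}\epsilon^{-2/3})$, conjectured that their method is optimal, and proved a lower bound of $\tilde\Omega(\sqrt n)$; see also [12]. For $\epsilon\le1/n$ these methods are no better than cutting planes. We know of no published $o(n)$ bound at that accuracy, even for a maximum of polynomially many unknown affine functions.

In this paper we close the gap between $\sqrt n$ and $n$ for programs of polynomial size.

- A program described by $s$ bits, unknown to the coordinator, is solved in $O(\sqrt n\ln(n/\epsilon))$ rounds of $O(n^4(s+\ln(n/\epsilon)))$ prices. More generally, $s$ can be replaced by the metric entropy of the family of dual functions (Theorem 3.8).
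- If the agents have polynomially many extreme plans, the coordinator's computations also take polynomial time (Theorem 3.9).
- With polynomially many prices per round, $\Omega(\sqrt{n/\ln n})$ rounds are necessary already for linear programs (Theorem 3.10).

We follow the cooling schedule of Kalai and Vempala [13] and Lovász and Vempala [14], which is related to an interior-point path [15]. It has about $\sqrt n$ temperatures, but in those works each temperature requires a long sequential random walk. Our contribution is to advance one temperature in a single round. The main tool is Theorem 3.3: a convex lower model that is accurate on most of a slightly stretched Gibbs distribution has nearly the correct partition function. We combine it with the Occam argument of learning theory [16]. The lower bound is a polyhedral version of the wall construction in [11].

Section II states the model and recalls the facts we need. Section III contains the method and its analysis, and Section IV gives applications.

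## II. Preliminaries

### A. Price decomposition of separable convex programs

Consider

$$
\phi^*=\min_{x_i\in X_i}\Big\{\phi(x):=\sum_{i=1}^M\phi_i(x_i)\ :\ r(x):=\sum_{i=1}^MA_ix_i-b=0\Big\},\tag{1}
$$

where $b\in\mathbb R^n$, $n\ge2$, each $X_i$ is compact and convex, and each $\phi_i$ is continuous and convex. Coupling inequalities can be included through bounded slack variables. Unmarked norms are Euclidean.

**Assumption 2.1.** The coordinator knows $G,R>0$ such that $\|r(x)\|\le G$ on $\prod_iX_i$ and some optimal multiplier has norm at most $R/2$.

The negated dual function

$$f(\lambda)=\max_{x_i\in X_i}\big[-\phi(x)-\langle\lambda,r(x)\rangle\big]$$

is convex and $G$-Lipschitz. Let $\Lambda$ be the ball of radius $R$ about the origin, and let $f_*=\min_\Lambda f=-\phi^*$.

In one *round* the coordinator announces $N$ prices. For each price $\lambda$, agent $i$ computes

$$x_i(\lambda)\in\arg\min_{x_i\in X_i}\big[\phi_i(x_i)+\langle\lambda,A_ix_i\rangle\big]$$

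and reports $\phi_i(x_i(\lambda))$ and $A_ix_i(\lambda)$. These reports determine $f(\lambda)$ and a *cut* $\ell_\lambda$, that is, an affine minorant of $f$ that is exact at $\lambda$. For almost every $\lambda$ the cut is the tangent plane.

We call $(\hat x,\hat\lambda)\in\prod_iX_i\times\Lambda$ an *$\epsilon$-solution* if

$$\phi(\hat x)+R\|r(\hat x)\|+f(\hat\lambda)\le\epsilon GR.\tag{2}$$

Since $\phi(\hat x)\ge\phi^*-\frac R2\|r(\hat x)\|$, this implies

$$|\phi(\hat x)-\phi^*|\le\epsilon GR,\qquad\|r(\hat x)\|\le2\epsilon G,\qquad f(\hat\lambda)-f_*\le\epsilon GR.$$

In the upper bounds we rescale so that $G=R=1$.

**Definition 2.2.** Let $\mathcal F$ be a family of convex 1-Lipschitz functions. A *$\xi$-net* is a subset $\mathcal H\subseteq\mathcal F$ such that every member of $\mathcal F$ is within $\xi$ of a member of $\mathcal H$, uniformly on $\Lambda$. The *metric entropy* $H(\xi)$ is the logarithm of the size of a smallest $\xi$-net.

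The coordinator knows a family $\mathcal F$ containing $f$. For example, $\mathcal F$ may consist of the duals of all programs that satisfy Assumption 2.1 and can be written with at most $s$ bits in a fixed format. Then $H(\xi)\le s+1$ for every $\xi$.

### B. Gibbs densities of convex functions

For a continuous convex function $g$ on $\Lambda$ and $\beta>0$, put

$$Z_g(\beta)=\int_\Lambda e^{-\beta g},\qquad p_\beta=\frac{e^{-\beta f}\,\mathbf 1_\Lambda}{Z_f(\beta)}.$$

We use Prékopa's theorem [17]: if $F(z,s)$ is jointly convex, with the value $+\infty$ allowed, then $\int e^{-F(z,s)}dz$ is log-concave in $s$. The following consequences are known; see [13], [14].

**Lemma 2.3.** The function $\ln Z_g(\beta)$ is convex and $\ln(\beta^nZ_g(\beta))$ is concave. Under the density proportional to $e^{-\beta g}$ on $\Lambda$, the mean of $g$ is at most $\min_\Lambda g+n/\beta$.

*Proof.* Convexity follows from Hölder's inequality. Translate the domain and subtract a constant so that $\min g=g(0)=0$. Then

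$$\beta^nZ_g(\beta)=\int_{\beta\Lambda}e^{-\beta g(z/\beta)}dz.$$

The function $\beta g(z/\beta)$, extended by $+\infty$, is jointly convex and nonincreasing in $\beta$. Hence the integral is log-concave and nondecreasing. Its logarithmic derivative is $n/\beta-\mathbb Eg$, which gives the last claim. ∎

## III. A new decomposition method based on annealing the multipliers

Throughout this section,

$$\theta=\frac1{2\sqrt n},\qquad\sigma=\frac1{18n},\qquad\delta=\frac1{2^{21}n^2}.$$

The letters $c$ and $C$ denote sufficiently small and sufficiently large positive absolute constants. We have not optimized them.

### A. Testing a lower model of the dual function

We first show that a lower model with a nearly correct partition function remains useful at the next temperature.

**Lemma 3.1.** Let $g\le f$ be continuous and convex on $\Lambda$, with $Z_g(\beta)\le2Z_f(\beta)$. Then

$$Z_g((1+\theta)\beta)\le6Z_f((1+\theta)\beta),\qquad\min_\Lambda g\ge f_*-3n/\beta.$$

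*Proof.* Let $\beta^\pm=(1\pm\theta)\beta$. Lemma 2.3 and $(1-\theta^2)^n\ge3/4$ give

$$Z_g(\beta^+)Z_g(\beta^-)\le\tfrac43Z_g(\beta)^2\le\tfrac{16}3Z_f(\beta)^2\le\tfrac{16}3Z_f(\beta^+)Z_f(\beta^-).$$

Since $Z_f(\beta^-)\le Z_g(\beta^-)$, the first claim follows.

For the second, put $V=\beta(f-f_*)\ge0$ and $U=\beta(g-f_*)\le V$. Let $U$ attain its minimum $u$ at $z_0$. By convexity,

$$2\int_\Lambda e^{-V}\ge\int_\Lambda e^{-U}\ge2^{-n}\int_\Lambda e^{-U((y+z_0)/2)}dy\ge2^{-n}e^{-u/2}\int_\Lambda e^{-V}.$$

Thus $u\ge-2(n+1)\ln2\ge-3n$. ∎

We would like to verify the hypothesis of this lemma by sampling. Samples from $p_\beta$ do not suffice. They rarely fall beyond a steep wall of $f$, and a model that omits the wall can have a much larger partition function. We therefore move each sample slightly away from a second sample, as in the stretch move of [18].

**Definition 3.2.** For a probability density $p$, let $\tilde p$ be the law of $y+\sigma(y-a)$, where $y$ and $a$ are independent with density $p$. A density $q$ *covers* $p$ if

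$$\int(p-7q)_+\le\delta/4.$$

The law $\tilde p$ is absolutely continuous. If $q$ covers $p$, then $\min(p,7q)$ has mass at least $1-\delta/4$. Applying this to both $y$ and $a$ gives

$$\tilde p(B)\le\delta/2+49\,\tilde q(B)\quad\text{for every measurable }B.\tag{3}$$

**Theorem 3.3.** Let $g\le f$ be continuous and convex on $\Lambda$, and let

$$B=\{\lambda\in\Lambda:\ \beta(f(\lambda)-g(\lambda))>\delta\}.$$

If $\tilde p_\beta(B)\le\delta$, then $Z_g(\beta)\le2Z_f(\beta)$.

*Proof.* Suppose the conclusion fails. Replace $g$ by a convex combination of $g$ and $f$ for which $Z_g(\beta)=2Z_f(\beta)$. This can only shrink $B$.

Define $U,V,u$ as in Lemma 3.1, and extend $U$ and $V$ by $+\infty$ outside $\Lambda$. Put

$$Z=\int e^{-V},\qquad p=e^{-V}/Z,\qquad\nu=e^{-U}/(2Z).$$

Both $p$ and $\nu$ are probability densities, $p\le2\nu$, and $u\ge-3n$. By Lemma 2.3 and Markov's inequality, the convex sets

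$$K=\{V\le16n\},\qquad K'=\{U\le u+16n\}$$

satisfy $p(K)\ge15/16$ and $\nu(K')\ge15/16$.

*Step 1: a short move toward a point of $K'$ rarely leaves $K$.* Let $\mu=1/(2048n)$ and fix $z\in K'$. Define

$$S_j(a)=z+(1-\mu)^j(a-z),\qquad D=\{a\in K:\ S_1(a)\notin K\}.$$

The sets $S_j(D)$, $j\ge0$, are disjoint. Indeed, suppose $S_i(a)=S_j(a')$ with $i<j$ and $a,a'\in D$. Then $a=S_{j-i}(a')$, so $S_1(a')$ lies between the points $a'$ and $a$ of $K$. This contradicts $a'\in D$.

For $0\le j<64$ we have $1-(1-\mu)^j\le1/(32n)$. Hence $S_j$ has Jacobian at least $31/32$, and by convexity

$$U(S_j(a))\le U(a)+\frac{U(z)-u}{32n}\le U(a)+\frac12.$$

It follows that $\nu(S_j(D))\ge\nu(D)/2$. Summing over these 64 disjoint sets gives $\nu(D)\le1/32$, and so $p(D)\le1/16$.

*Step 2: choice of a center.* Draw $a\sim p$ and $z\sim\nu$ independently. By Step 1, both $a$ and $a+\mu(z-a)$ lie in $K$, except with probability $3/16$. The conditional probability of this exception given $a$ therefore exceeds $1/4$ on a set of $p$-measure at most $3/4$.

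Likewise, $p\{y:y+\sigma(y-a)\in B\}$ exceeds $5\delta$ on a set of centers $a$ of $p$-measure at most $1/5$. Since $3/4+1/5<1$, we can fix $a\in K$ with

$$\nu\{z:a+\mu(z-a)\in K\}\ge\tfrac34,\qquad p\{y:y+\sigma(y-a)\in B\}\le5\delta.\tag{4}$$

*Step 3: dilation about the center.* For $s\ge1$ define

$$V_s(z)=17n+s\Big[V\Big(a+\frac{z-a}s\Big)-17n\Big],\qquad I(s)=\int e^{-\max\{U,V_s\}}.$$

The function $V_s(z)$ is jointly convex in $(z,s)$, so $\ln I$ is concave by Prékopa's theorem. Also $I(1)=Z$.

On the first set in (4) we have $V_{1/\mu}\le17n-n/\mu\le-3n\le U$. Therefore

$$I(1/\mu)\ge\tfrac34\cdot2Z=\tfrac32Z.$$

Now take $s=1+\sigma$. Outside $B$ we have $U\ge V-\delta$, so the complement of $B$ contributes at most $e^\delta Z$ to $I(s)$. On $B$, substitute $z=y+\sigma(y-a)$ and use $V\ge0$ together with (4):

$$\int_Be^{-V_s}\le(1+\sigma)^ne^{17n\sigma}\cdot5\delta Z\le5e\,\delta Z.$$

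Thus $I(1+\sigma)\le(1+15\delta)Z$. Concavity now yields

$$\ln\frac32\le\ln\frac{I(1/\mu)}{I(1)}\le\frac{15\delta}{\mu\sigma}=\frac{15\cdot2048\cdot18}{2^{21}}<0.27,$$

which is false. ∎

We will apply this theorem to a common minorant of several candidate functions. To construct that minorant, we need agreement of values to imply agreement of gradients at most points.

**Lemma 3.4.** Let $h$ be convex and 1-Lipschitz, and let $\xi>0$ and $0<\zeta\le1$. Let $E$ be the set of interior points of $\Lambda$ at which $f$ and $h$ are differentiable, $|h-f|\le\xi$, and $\|\nabla h-\nabla f\|_\infty>\zeta$. Then

$$\tilde p_\beta(E)\le36n(2n+4\beta)\,\xi/\zeta^2.$$

*Proof.* Let $E_i$ be the part of $E$ where $|\partial_i(h-f)|>\zeta$. Along a chord parallel to $e_i$, the right derivatives of $h$ and $f$ are nondecreasing and lie in $[-1,1]$. Divide the chord into at most $9/\zeta$ intervals on each of which their sum varies by at most $\zeta/2$. Their difference then also varies by at most $\zeta/2$.

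On an interval meeting $E_i$, the function $h-f$ is monotone with absolute slope at least $\zeta/2$. So $E_i$ occupies length at most $4\xi/\zeta$ of that interval. Consequently, every section of $E_i$ parallel to $e_i$ has length at most $36\xi/\zeta^2$. For each fixed $a$, the same holds for the preimage of $E_i$ under $y\mapsto y+\sigma(y-a)$. Hence

$$\tilde p_\beta(E_i)\le\frac{36\xi}{\zeta^2}\int\hat p(y')\,dy',$$

where $y'$ denotes the other $n-1$ coordinates and $\hat p(y')$ is the maximum of $p_\beta$ on the line over $y'$.

Let $t=1/(2n+4\beta)$, and let $y\in\Lambda$ attain this maximum. The segment $\{(1-t)y+t\tau e_i:|\tau|\le1\}$ lies in $\Lambda$ over the point $(1-t)y'$. It has length $2t$ and stays within $2t$ of $y$. Integrating $p_\beta$ over these segments gives

$$1\ge2t(1-t)^{n-1}e^{-2t\beta}\int\hat p\ \ge\ t\int\hat p.$$

Summing over $i$ completes the proof. ∎

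### B. An annealing-based decomposition method

Fix an accuracy $\epsilon$ and a failure probability $\alpha$, both in $(0,1/2]$. Let $\beta_k=\frac12(1+\theta)^k$, and let $T$ be the first index with $\beta_T\ge7n/\epsilon$. Then

$$\beta_T\le11n/\epsilon,\qquad T\le3\sqrt n\ln(14n/\epsilon)+1.$$

Choose

$$\xi=c\,\epsilon^3n^{-13},\qquad N=\Big\lceil Cn^4\Big(H(\xi)+\ln\frac n{\epsilon\alpha}\Big)\Big\rceil.\tag{5}$$

Let $\mathcal H$ be a smallest $\xi$-net of $\mathcal F$, and let $q_0$ be the uniform density on $\Lambda$.

**Algorithm 3.5.** **for** $k=0,\dots,T$ **do**

1. Draw $N$ independent prices from $\tilde q_k$ and collect the agents' reports in parallel. If $k=T$, leave the loop.
2. Let $\mathcal H_k$ consist of those $h\in\mathcal H$ with $|h-f|\le\xi$ at all of these prices that lie in $\Lambda$. Put $Z^*=\max_{h\in\mathcal H_k}Z_h(\beta_{k+1})$.
3. Start with $w=0$ on $\Lambda$. While some $h\in\mathcal H_k$ satisfies
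$$\int_\Lambda\big(e^{-\beta_{k+1}h}-w\big)_+>\frac\delta{28}Z^*,$$
replace $w$ by $\max\{w,e^{-\beta_{k+1}h}\}$.
4. Set $q_{k+1}=w/\int_\Lambda w$.

Let $\lambda^1,\dots,\lambda^N$ be the prices of the last round. Take as $\hat\lambda$ the one in $\Lambda$ with the smallest value of $f$. Solve the restricted master problem

$$\min_{\omega\ge0,\ \sum_j\omega_j=1}\ \sum_j\omega_j\phi(x(\lambda^j))+\Big\|\sum_j\omega_jr(x(\lambda^j))\Big\|,\tag{6}$$

and let agent $i$ form $\hat x_i=\sum_j\omega_jx_i(\lambda^j)$.

Step 3 is optimistic: it gives probability to every region that matters for some remaining candidate. This prevents errors from accumulating over the rounds.

### C. Efficiency estimates in terms of metric entropy

The analysis maintains one invariant, namely that $q_k$ covers $p_{\beta_k}$. Probabilities in the next two lemmas are conditional on the earlier rounds.

**Lemma 3.6.** If $k<T$ and $q_k$ covers $p_{\beta_k}$, then $q_{k+1}$ covers $p_{\beta_{k+1}}$ with probability at least $1-\alpha/(T+1)$.

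*Proof.* Write $\beta=\beta_k$ and $\beta'=\beta_{k+1}$, and put

$$J=\frac{196}\delta,\qquad\delta_1=\frac\delta{196J},\qquad\zeta=\frac\delta{4\sqrt n\,\beta_T}.$$

For sufficiently small $c$, the choice of $\xi$ in (5) ensures that

$$\beta_T(\xi+2\sqrt n\,\zeta)\le\delta,\qquad36Jn(2n+4\beta_T)\,\xi/\zeta^2\le\delta/4.\tag{7}$$

For $h\in\mathcal H$, let $B_h=\{\lambda\in\Lambda:|h(\lambda)-f(\lambda)|>\xi\}$. If $\tilde q_k(B_h)>\delta_1$, then $h$ survives Step 2 with probability at most $e^{-N\delta_1}$. Since $1/\delta_1=O(n^4)$, a union bound shows that, with the stated probability,

$$\tilde q_k(B_h)\le\delta_1\quad\text{for all }h\in\mathcal H_k.$$

Assume that this holds. We claim that any $h_1,\dots,h_j\in\mathcal H_k$ with $j\le J$ satisfy

$$\int_\Lambda\max_{i\le j}e^{-\beta'h_i}\le6Z_f(\beta').\tag{8}$$

Let $A$ be the set of interior points of $\Lambda$ at which $f,h_1,\dots,h_j$ are differentiable and

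$$|h_i-f|\le\xi,\qquad\|\nabla h_i-\nabla f\|_\infty\le\zeta\qquad(i\le j).$$

By (3), Lemma 3.4 and (7),

$$\tilde p_\beta(\Lambda\setminus A)\le\delta/2+49J\delta_1+\delta/4=\delta.$$

Take a constant $g_0$ that lies below all these functions on $\Lambda$, and define

$$g=\max\Big\{g_0,\ \sup_{y\in A}\ell_y-\xi-2\sqrt n\,\zeta\Big\}.$$

This function is convex and Lipschitz. For $y\in A$, the tangent plane of $h_i$ at $y$ differs from $\ell_y$ by at most $\xi+2\sqrt n\,\zeta$ on $\Lambda$. Hence $g\le\min\{f,h_1,\dots,h_j\}$ on $\Lambda$. By (7), we also have $\beta(f-g)\le\delta$ on $A$. Theorem 3.3 and Lemma 3.1 now give $Z_g(\beta')\le6Z_f(\beta')$, which proves (8).

Let $h^*\in\mathcal H$ be within $\xi$ of $f$. Then $h^*\in\mathcal H_k$, and (7) gives $e^{-\beta'f}\le\frac76e^{-\beta'h^*}$. Together with (8) for $j=1$, this shows that

$$\tfrac67Z_f(\beta')\le Z^*\le6Z_f(\beta').$$

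If Step 3 made $J$ replacements, we would have $\int w>7Z^*\ge6Z_f(\beta')$ at that point, contrary to (8). So it stops earlier, with $\int w\le6Z_f(\beta')$. In particular, $\frac76w/Z_f(\beta')\le7q_{k+1}$. The stopping condition for $h^*$ then gives

$$\int(p_{\beta'}-7q_{k+1})_+\le\frac7{6Z_f(\beta')}\int_\Lambda\big(e^{-\beta'h^*}-w\big)_+\le\frac76\cdot\frac\delta{28}\cdot6=\frac\delta4.\qquad∎$$

The last round supplies both a primal and a dual solution. Its analysis does not use the family $\mathcal F$.

**Lemma 3.7.** Suppose that $q_T$ covers $p_{\beta_T}$ and that

$$N\ge Cn^2\big(n\ln(n/\epsilon)+\ln(1/\alpha)\big).$$

Then the output is an $\epsilon$-solution with probability at least $1-\alpha/(T+1)$.

*Proof.* Write $\beta=\beta_T$. For $z\in\Lambda$, let $B_z$ be the set of differentiability points $y\in\Lambda$ with $\ell_y(z)\ge f_*-4n/\beta$. We claim that $\tilde p_\beta(B_z)>\delta$.

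Suppose not. Let $g$ be the supremum of the constant $f_*-4n/\beta$ and the tangent planes at differentiability points of $\Lambda\setminus B_z$. Then $g\le f$ on $\Lambda$, with equality almost everywhere on $\Lambda\setminus B_z$. Theorem 3.3 and Lemma 3.1 give $g(z)\ge f_*-3n/\beta$. This contradicts $g(z)=f_*-4n/\beta$.

The set $B^*=\{y\in\Lambda:f(y)\le f_*+2n/\beta\}$ also has $\tilde p_\beta$-measure greater than $\delta$. Indeed, $p_\beta(B^*)\ge1/2$ by Lemma 2.3. With $V=\beta(f-f_*)$, the density of $\tilde p_\beta$ at $y\in\Lambda$ is

$$(1+\sigma)^{-n}\,\mathbb E_a\,p_\beta\Big(\frac{y+\sigma a}{1+\sigma}\Big)\ge e^{-n\sigma}p_\beta(y)\,\mathbb E_ae^{-\sigma V(a)}\ge e^{-1/9}p_\beta(y),$$

where the last step uses Jensen's inequality and $\mathbb EV\le n$.

By (3), all these sets have $\tilde q_T$-measure greater than $\delta/98$. Take a $(1/\beta)$-net of $\Lambda$ with at most $(3\beta)^n$ points. By a union bound, with the stated probability the last sample meets $B^*$ and meets $B_z$ for every net point $z$. Since the cuts are 1-Lipschitz,

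$$f(\hat\lambda)\le f_*+\frac{2n}\beta,\qquad\min_{z\in\Lambda}\max_j\ell_{\lambda^j}(z)\ge f_*-\frac{4n+1}\beta.$$

By the minimax theorem, the last minimum is the negative of the value of (6). Convexity of $\phi$ now bounds the left side of (2) by $7n/\beta\le\epsilon$. ∎

We can now state the main result.

**Theorem 3.8.** For every $f\in\mathcal F$, Algorithm 3.5 returns an $\epsilon$-solution with probability at least $1-\alpha$. It uses at most

$$3\sqrt n\,\ln(14n/\epsilon)+2$$

rounds, each with

$$O\Big(n^4\Big(H(c\epsilon^3n^{-13})+\ln\frac n{\epsilon\alpha}\Big)\Big)$$

prices. The computation of $\hat\lambda$ uses only values of $f$.

*Proof.* Since $f$ varies by at most 2 on $\Lambda$ and $\beta_0=1/2$, we have $p_{\beta_0}\le e\,q_0$. Thus $q_0$ covers $p_{\beta_0}$. Apply Lemma 3.6 for $k=0,\dots,T-1$, then Lemma 3.7, and add the failure probabilities. ∎

The number of rounds is independent of $\mathcal F$, of the number of agents and of their dimensions. The value of (6) plus $f(\hat\lambda)$ is also a computable certificate of accuracy, valid even if $f\notin\mathcal F$.

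### D. Efficiency estimates for polyhedral agents

Algorithm 3.5 searches a net, which can take exponential time. For polyhedral agents the usual cutting-plane model can replace this search. Write

$$f(\lambda)=\langle\lambda,b\rangle+\sum_if_i(\lambda),\qquad f_i(\lambda)=\max_{x_i\in X_i}\big[-\phi_i(x_i)-\langle\lambda,A_ix_i\rangle\big].$$

Suppose that $f_i$ is a maximum of $Q_i$ unknown affine functions, and that a bound $Q\ge\sum_iQ_i$ is known. This holds, for example, when $\phi_i$ is linear and $X_i$ is a polytope with $Q_i$ vertices. Replace Steps 2–4 by the following step.

**2′.** Let $g_{ik}$ be the maximum of the cuts for $f_i$ reported so far. Put $g_k=\langle\cdot,b\rangle+\sum_ig_{ik}$, and take $q_{k+1}\propto e^{-\beta_{k+1}g_k}$ on $\Lambda$.

The result is Dantzig–Wolfe column generation with prices sampled from the current model.

**Theorem 3.9.** With $N=\lceil Cn^2(Q+n\ln(n/\epsilon)+\ln(1/\alpha))\rceil$, this method returns an $\epsilon$-solution with probability at least $1-\alpha$ in at most $3\sqrt n\ln(14n/\epsilon)+2$ rounds. With failure probability at most $2\alpha$, the coordinator can run it in a number of arithmetic operations polynomial in $n$, $Q$ and $\ln(1/(\epsilon\alpha))$.

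*Proof.* Suppose that $q_k$ covers $p_{\beta_k}$. Almost surely every reported cut is one of the affine pieces of its agent. Hence $g_k$ belongs to a fixed family of at most $2^Q$ functions. It lies below $f$ and agrees with $f$ at every sampled price. Therefore, except with probability $2^Qe^{-N\delta/98}$,

$$\tilde q_k\{\lambda\in\Lambda:g_k(\lambda)<f(\lambda)\}\le\delta/98.$$

By (3), Theorem 3.3 and Lemma 3.1, we obtain $Z_{g_k}(\beta_{k+1})\le6Z_f(\beta_{k+1})$. Since $g_k\le f$, this gives $p_{\beta_{k+1}}\le6q_{k+1}$ pointwise. Induction and Lemma 3.7 prove the first claim.

Each $g_k$ is an explicit convex 1-Lipschitz function on the unit ball. By [14], its Gibbs density can be sampled within total variation distance $\tau$ using a number of evaluations and operations polynomial in $n$, $\ln\beta_T$ and $\ln(1/\tau)$. These evaluations do not involve the agents. Taking $\tau=\alpha/(2N(T+1))$ changes the success probability by at most $\alpha$. Finally, (6) is a convex program of polynomial size. It suffices to run the method with accuracy $\epsilon/2$ and solve (6) to accuracy $\epsilon/2$. ∎

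### E. Optimality of the estimates

The next construction combines Nemirovski's chain [9] with a wall of the kind introduced in [11]. We make the wall polyhedral and the data rational, so that the lower bound applies to a class covered by Theorem 3.8.

**Theorem 3.10.** Let $\epsilon\le1/(2000\sqrt n)$. Consider a randomized method that uses $N$ prices per round and fewer than

$$L=\Big\lfloor c\sqrt{n/\ln(nN)}\Big\rfloor$$

rounds. There is a linear program of the form (1), with bit size bounded by a fixed polynomial in $n$, on which the method finds an $\epsilon$-solution with probability at most $1/2$.

*Proof.* We may assume $L\ge1$. Let $\mathbb B$ be the Euclidean unit ball. Take a four-wise independent family of $O(n^2)$ sign vectors $v$ [19], and let $Y$ be the zonotope with support function $\mathbb E_v|\langle v,\lambda\rangle|$. The second moment of $\langle v,\lambda\rangle$ is $\|\lambda\|^2$ and the fourth is at most $3\|\lambda\|^4$. Hölder's inequality therefore gives $\frac12\mathbb B\subseteq Y\subseteq\mathbb B$.

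Put $\rho=1/(48L)$. Draw a uniformly random orthonormal system $u_1,\dots,u_L$. Round each $u_t$ to a rational vector $a_t$, with $O(\ln n)$ bits per entry and $\|a_t-u_t\|\le\rho^2$. Define

$$Y_t=\{y\in Y:|\langle a_s,y\rangle|\le2\rho\text{ for }s\le t\},\qquad W_t(\lambda)=\max_{y\in Y_t}\langle y,\lambda\rangle.$$

The program has a single agent. It minimizes $\eta$ subject to the coupling constraint $-y=0$, over

$$(y,\eta)\in\operatorname{conv}\big((Y_L\times\{4L\})\cup\{(a_t,t):t\le L\}\big).$$

With auxiliary variables, this is a feasible linear program of polynomial size. Its negated dual function is

$$f(\lambda)=\max\Big\{W_L(\lambda)-4L,\ \max_{t\le L}\big(\langle a_t,\lambda\rangle-t\big)\Big\}.$$

The agent breaks ties in the displayed order and uses the lexicographically first maximizer in $Y_L$.

At $\lambda^\circ=-2L\sum_tu_t$ we have $W_L(\lambda^\circ)\le6\rho L^2=L/8$ and $\langle a_t,\lambda^\circ\rangle\le-2L+1$. Thus $\min f\le-2L$. Since $\rho\mathbb B\subseteq Y_L$, we also have $W_L(\lambda)\ge\rho\|\lambda\|$. All minimizers therefore have norm at most $192L^2$, and Assumption 2.1 holds with $G=2$ and $R=400L^2$.

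Treat the output $\hat\lambda$ as a price in round $L$. Consider an auxiliary run in which round $t$ is answered according to

$$f^t(\lambda)=\max\Big\{W_{t-1}(\lambda)-4L,\ \max_{s\le t}\big(\langle a_s,\lambda\rangle-s\big)\Big\}.$$

In this run the prices of round $t$ depend only on $u_1,\dots,u_{t-1}$ and the method's own randomness.

For such a price $\lambda$, let $y$ be the selected maximizer in $Y_{t-1}$. Let $\lambda_\perp$ be the component of $\lambda$ orthogonal to $u_1,\dots,u_{t-1}$. Put $z=\lambda_\perp/\|\lambda_\perp\|$, or $z=0$ if $\lambda_\perp=0$. Conditionally on the past, each $u_s$ with $s\ge t$ is uniform on the unit sphere of a subspace of dimension at least $n/2$. The spherical cap bound shows that

$$|\langle u_s,y\rangle|\le\rho,\qquad|\langle u_s,z\rangle|\le\rho\qquad(s\ge t)\tag{9}$$

holds for all prices in all rounds, except with probability $4NL^2e^{-n\rho^2/4}\le1/2$.

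Assume (9). Then $y\in Y_L$, so $W_{t-1}$ and $W_L$ have the same value $W$ and the same selected maximizer at $\lambda$. Also $z/2\in Y_L$, so $W\ge\|\lambda_\perp\|/2$. For $s\ge t$ we obtain

$$|\langle a_s,\lambda\rangle|\le\rho\|\lambda_\perp\|+\rho^2\|\lambda\|\le3\rho W=\frac W{16L}.$$

If $W<8L$, the affine piece with index $t$ strictly exceeds all later pieces and exceeds $-t-1/2$. If $W\ge8L$, the term $W-4L\ge W/2$ is positive and strictly exceeds all later pieces.

In both cases $f$ and $f^t$ give the same report, and $f(\lambda)>-L-1/2$. By induction on $t$, the true and auxiliary runs coincide. Hence

$$f(\hat\lambda)-f_*>L-1/2>\epsilon GR.$$

Averaging over the random program proves the theorem. ∎

Thus, for programs of polynomial size, a sufficiently large polynomial number of prices, and $n^{-O(1)}\le\epsilon\le1/(2000\sqrt n)$, the optimal number of rounds lies between $c\sqrt{n/\ln n}$ and $O(\sqrt n\ln n)$.

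## IV. Applications

### A. Separable programs

Theorem 3.8 applies to separable linear, quadratic and semidefinite programs with rational data. These include the distributed model predictive control problems of [1] with polyhedral state and input sets. The coordinator needs only $G$, $R$ and a bound on the length of the data. The local state dimensions and numbers of local constraints affect $N$, but not the number of rounds.

A finite description is not necessary. Consider network utility maximization with $n$ links of known capacity and $M$ users with unknown routes. Suppose the utilities are arbitrary concave 1-Lipschitz functions on $[0,1]$ that vanish at zero. Such functions have $\tau$-nets of size $e^{O(1/\tau)}$, and changing every utility by at most $\tau$ changes the dual function by at most $M\tau$. For $GR\ge1$ this gives

$$H(\xi)=O(Mn+M^2/\xi).$$

Hence $O(\sqrt n\ln(n/\epsilon))$ rounds suffice, with a number of prices polynomial in $M$, $n$ and $1/\epsilon$.

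### B. Parallel minimization of convex and submodular functions

The dual part of Theorem 3.8 does not use separability. Every family of Lipschitz convex functions with entropy polynomial in $n$ and $1/\xi$ can be minimized over the unit ball in $O(\sqrt n\ln(n/\epsilon))$ rounds of $\operatorname{poly}(n,1/\epsilon)$ value queries. At $\epsilon=1/n$ this gives $\tilde O(\sqrt n)$ rounds, compared with $\tilde O(n)$ in [7], [11], [12]. In particular, no such family can establish the optimality conjectured in [11] at $\epsilon=n^{-\gamma}$ with $\gamma>1/4$.

Finally, let $F:2^{\{1,\dots,n\}}\to\{-D,\dots,D\}$ be submodular, with $F(\emptyset)=0$ and an unknown description of $s$ bits. Its Lovász extension $\hat F$ is convex and $2D\sqrt n$-Lipschitz on $\mathbb R^n$, and it can be evaluated by $n$ simultaneous queries to $F$ [20]. Apply Theorem 3.8 to

$$\hat F+2D\sqrt n\,\operatorname{dist}(\cdot,[0,1]^n)$$

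on the ball of radius $\sqrt n$, with absolute accuracy $1/2$. Projecting the output onto the cube does not increase this objective. By integrality, the best threshold set of the projected point minimizes $F$.

Exact minimization therefore takes $O(\sqrt n\ln(nD))$ rounds of $\operatorname{poly}(n,s,\ln D)$ queries. For comparison, the bound in [21], which needs no assumption on the description, is $\tilde O(n^{1/3}D^{2/3})$ rounds.

## V. Conclusions

For separable convex programs of polynomial size, the number of rounds of parallel price coordination needed at high accuracy is $\sqrt n$ up to logarithmic factors. The agents solve only their ordinary Lagrangian subproblems, and the method returns a primal solution with a duality certificate.

Three limitations remain. The method saves rounds by using many prices, and we make no claim that it is practical with the present constants. Polynomial running time for the coordinator is proved only for polyhedral agents with polynomially many pieces. Finally, the family of all Lipschitz convex functions has exponential entropy, so our results do not determine its parallel complexity.
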